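\documentclass[11pt,letter]{article}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\def\Re{\mathbb R}
\def\EXP{\mathbb{E}}
\def\PR{\mathrm{Pr}}
\newcommand{\CF}{\chi_{\mathrm{cf}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Conflict-Free Coloring of Points with respect to Rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A coloring of a finite planar point set is \emph{conflict-free} if every axis-parallel rectangle that meets the set contains a point whose color is unique in that rectangle. Let $\CF(n)$ be the number of colors needed for $n$ points in the worst case. Estimating $\CF(n)$ has been an open problem since conflict-free colorings were introduced in 2002. The best bounds that we are aware of are $\Omega(\log n)$ and $O(n^{0.368})$. We prove that
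\[\CF(n)=n^{\Theta(1/\log\log n)}.\]
This follows from two matching results on Hasse diagrams.
\begin{itemize}
\item The Hasse diagram of every two-dimensional partial order on $n$ elements has an independent set of size $n^{1-O(1/\log\log n)}$. The proof sorts the points by their depth at different scales.
\item There are two-dimensional partial orders on $n$ elements whose Hasse diagrams have no independent set larger than $n^{1-\Omega(1/\log\log n)}$. The previous record was of order $n\log\log n/\log n$.
\end{itemize}
The same two bounds hold for Delaunay graphs with respect to axis-parallel rectangles.
\end{abstract}

\section{Introduction}
Conflict-free coloring was introduced by Even, Lotker, Ron, and Smorodinsky~\cite{ELRS} to model frequency assignment in cellular networks; see~\cite{Survey} for a survey. A coloring of a point set is \emph{conflict-free} with respect to a family of regions if every region that meets the set contains a point whose color appears nowhere else in the region. For disks in the plane, $\Theta(\log n)$ colors are necessary and sufficient~\cite{ELRS}. The following case, which goes back to~\cite{ELRS} and to Har-Peled and Smorodinsky~\cite{HS}, has turned out to be much harder.

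\begin{quote}
\emph{How many colors are needed for a conflict-free coloring of $n$ points in the plane with respect to axis-parallel rectangles?}
\end{quote}

\noindent We denote the worst-case answer by $\CF(n)$. From now on all rectangles are axis-parallel.

The question is essentially one about independent sets. The \emph{Delaunay graph} of a point set $P$ joins two points if some rectangle contains them and no other point of $P$. Its edges must be properly colored in any conflict-free coloring. Conversely, large independent sets in Delaunay graphs yield conflict-free colorings with few colors. The Delaunay graph for disks is planar, but the one for rectangles can have quadratically many edges.

Har-Peled and Smorodinsky~\cite{HS} showed that $\CF(n)=O(\sqrt n)$. Ajwani, Elbassioni, Govindarajan, and Ray~\cite{AEGR} lowered the exponent to about $0.382$, and Chan~\cite{Chan} lowered it to $0.368$. Already $n$ points on a line need $\Omega(\log n)$ colors. To the best of our knowledge these are the current bounds. They leave open whether $\CF(n)$ is polylogarithmic, polynomial, or neither. We show that it is neither.

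\subsection{Other Related Results}
Even et al.~\cite{ELRS} asked whether Delaunay graphs for rectangles always have independent sets of linear size. Chen, Pach, Szegedy, and Tardos~\cite{CPST} gave a negative answer by using random point sets. Jin, Kwan, and Lichev~\cite{JKL} later showed that the independence number for a random set is typically $\Theta(n\log\log n/\log n)$.

Half of the Delaunay graph is the Hasse diagram of a two-dimensional partial order. K\v{r}\'{\i}\v{z} and Ne\v{s}et\v{r}il~\cite{KN} proved that such diagrams can have arbitrarily large chromatic number. Their independence number was studied in~\cite{MP,CPST,JKL}. If the dimension is not restricted, then the chromatic number can be $\Omega(n^{1/4})$, as shown by Suk and Tomon~\cite{ST}.

Another line of work colors tuples of points instead of single points. Jartoux, Keller, Smorodinsky, and Yuditsky~\cite{JKSY} found conflict-free colorings of pairs with respect to rectangles that use $O(\log^2 n)$ colors. Biniaz, De Carufel, Maheshwari, Smid, Smorodinsky, and Stojakovi\'{c}~\cite{BDMSSS} obtained polychromatic colorings of tuples from the notion of \emph{depth}, which is the least number of other points in a range that contains the tuple.

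\subsection{Preliminaries}
We write $\log$ for the binary logarithm and $[N]$ for $\{0,\dots,N-1\}$. A point set is in \emph{general position} if no two of its points share a coordinate. Our induction needs point sets with ties.

\begin{definition}[Configuration]
A configuration is a finite set $V$ of points, each with two real coordinates $x(p)$ and $y(p)$. Different points may agree in one or both coordinates. We write $p<q$ if $x(p)<x(q)$ and $y(p)<y(q)$.
\end{definition}

An \emph{antichain} is a set with no two points $p<q$. A pair $p<q$ is a \emph{cover pair} if no $o\in V$ satisfies $p<o<q$. The cover pairs are the edges of the \emph{Hasse diagram} of $V$. We call a set \emph{independent} if it contains no cover pair, and we denote the largest size of such a set by $\alpha(V)$. The partial orders of dimension at most two are exactly the orders of point sets in general position.

\begin{lemma}\label{lem:coarse}
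Let $p<q$ be a cover pair of $V$, and let $W\subseteq V$ contain $p$ and $q$. Replace $x$ and $y$ on $W$ by non-decreasing functions of $x$ and of $y$, respectively. If $p$ and $q$ still differ in both coordinates, then they form a cover pair of the new configuration.
\end{lemma}
\begin{proof}
A point strictly between $p$ and $q$ in both new coordinates is strictly between them in both old coordinates.
\end{proof}

We use one known result, and only for a single fixed value of $\gamma$.

\begin{lemma}[Chen, Pach, Szegedy, and Tardos~\cite{CPST}]\label{lem:cpst}
For every $\gamma>0$ there is a two-dimensional partial order, on some number $N\ge1$ of elements, whose Hasse diagram has independence number at most $\gamma N$.
\end{lemma}

\subsection{Our Contributions}
We determine the exponent of $\CF(n)$ up to a constant factor.

\begin{theorem}\label{thm:main}
It holds that $\CF(n)=n^{\Theta(1/\log\log n)}$. Moreover, over all sets of $n$ points in general position, the largest chromatic number of the Delaunay graph is $n^{\Theta(1/\log\log n)}$, and its smallest independence number is $n^{1-\Theta(1/\log\log n)}$. The last two statements also hold for the Hasse diagram.
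\end{theorem}

The upper bound on the number of colors comes from the next theorem.

\begin{theorem}\label{thm:upper}
There is a constant $C$ such that, for all $n\ge4$, every configuration $V$ with at most $n$ points satisfies $\alpha(V)\ge |V|\cdot n^{-C/\log\log n}$.
\end{theorem}

The proof has parallels with two ideas of Biniaz et al.~\cite{BDMSSS}. One is to classify pairs by the order of magnitude of their depth. The other is to control shallow pairs by a random sample, in the manner of Clarkson and Shor~\cite{CS}. Their theorems do not apply directly, because every Delaunay edge has depth zero in their sense. We instead measure depth in a canonical box around the lower endpoint of the edge, which gives each point one depth for each scale. If the depth of a typical point never drops much as the scale gets finer, then random sampling finds a large independent set. If it does drop, then the problem splits into three problems whose sizes have a much smaller product. Recursion on grids was used for this problem in~\cite{AEGR,Chan}; what is new is that the depths choose the split.

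The bound of Theorem~\ref{thm:upper} is best possible, apart from the value of $C$.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that, for all sufficiently large $n$, some set $P$ of $n$ points in general position satisfies $\alpha(P)\le n^{1-c/\log\log n}$.
\end{theorem}

To prove this we start from Lemma~\ref{lem:cpst} and repeatedly apply a product construction that roughly squares the ratio $\alpha(P)/|P|$.

\section{Large Independent Sets via Depth}
In this section we prove Theorem~\ref{thm:upper}. Fix $n\ge4$ and set
\[m:=\lceil\sqrt{\log n}\,\rceil,\qquad r:=2^m,\qquad L:=4m^2 .\]
Note that $r^m\ge n$. For a real $a\ge1$, let $R(a)$ be the maximum of $|V|/\alpha(V)$ over all nonempty configurations with at most $n$ points and at most $a$ distinct $x$-coordinates. By symmetry, the same bound applies to configurations with at most $a$ distinct $y$-coordinates. Points with the same $x$-coordinate are independent, so $R(a)\le a$.

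\begin{lemma}\label{lem:recursion}
There is a number $\Lambda=2^{O(m)}$ such that, for all $1\le a\le n$ and all $\tau\ge1$,
\[R(a)\le\Lambda\cdot\max\Big\{\tau,\ \sup R(a_1)R(a_2)R(a_3)\Big\},\]
where the supremum is over all $a_1,a_2,a_3\ge1$ with $a_1a_2a_3\le a/\tau$.
\end{lemma}

We first set up the notion of depth, and then prove this lemma.

\subsection{Boxes and Depth}
Let $V$ be a configuration as in the definition of $R(a)$, where $1<a\le n$; the case $a=1$ is trivial. Let $k$ be the least integer with $r^k\ge a$. Then $1\le k\le m$ and $r^k\le ra$. After replacing coordinates by their ranks, we can write each $x$-coordinate with $k$ digits and each $y$-coordinate with $m$ digits in base $r$.

An \emph{$i$-strip} consists of the points whose $x$-coordinates begin with $i$ given digits. A \emph{$j$-band} consists of the points whose $y$-coordinates begin with $j$ given digits. An \emph{$(i,j)$-box} is the intersection of an $i$-strip and a $j$-band. We call the $k$-strips \emph{columns}.

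For $p\in V$ and $0\le i\le k$, let $j_p(i)$ be the least $j\ge 0$ such that the $(i,j)$-box of $p$ contains no point $q>p$. This number is at most $m$, it is non-increasing in $i$, and $j_p(k)=0$. There are at most $\binom{k+m}{k}\le4^m$ such sequences. Hence there is a set $U\subseteq V$ with
\begin{equation}\label{eq:U}
|U|\ge|V|/4^m
\end{equation}
whose points all have the same sequence, which we denote by $j(i)$. Set $j^-(i):=\max\{j(i)-1,0\}$. We refer to the $(i,j(i))$-boxes as \emph{boxes of scale $i$}.

\begin{lemma}\label{lem:boxes}
Let $0\le i\le k$.
\begin{enumerate}
\item[(a)] The points of $U$ in a box of scale $i$ form an antichain.
\item[(b)] If $p<q$ is a cover pair of $V$ with $p\in U$, and $p$ and $q$ are in different $i$-strips, then they are in the same $j^-(i)$-band.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds by the definition of $j(i)$. In (b) we may assume that $j^-(i)\ge1$. By the minimality of $j(i)$, the $(i,j^-(i))$-box of $p$ contains a point $o>p$. If $q$ were in a different $j^-(i)$-band, then $q$ would be to the right of this box and above it. This would give $p<o<q$.
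\end{proof}

\begin{definition}[Depth]
The depth $d_i(p)$ of a point $p\in U$ at scale $i$ is the number of points of $U$ in the box of scale $i$ that contains $p$.
\end{definition}

One may think of $d_i(p)$ as the depth of the cover pairs $p<q$ whose $x$-coordinates first differ in the $i$-th digit.

Order $U$ by increasing $x$, break ties by decreasing $y$, and break the remaining ties arbitrarily. Denote this order by $\preceq$. Along an antichain in this order, $y$ is non-increasing. We say that $p\in U$ is \emph{regular} if the following two conditions hold.
\begin{enumerate}
\item[(R1)] For all $0\le s<t\le k$, the $(s,j^-(t))$-box of $p$ has at most $Lr^{t-s+1}d_t(p)$ points of $U$.
\item[(R2)] For all $0\le t<k$, the $(t+1,j(t))$-box of $p$ has at least $d_t(p)/(rL)$ points $q\in U$ with $q\preceq p$.
\end{enumerate}

\begin{lemma}\label{lem:regular}
At least half of the points of $U$ are regular.
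\end{lemma}
\begin{proof}
Fix $s<t$. An $(s,j^-(t))$-box with $z$ points of $U$ is a union of at most $r^{t-s+1}$ boxes of scale $t$. Those with fewer than $z/(Lr^{t-s+1})$ points of $U$ contain at most $z/L$ such points in total. Thus (R1) fails for this pair on at most $|U|/L$ points.

Now fix $t$. A box of scale $t$ with $d$ points of $U$ is a union of $r$ boxes of type $(t+1,j(t))$. In each of them at most $d/(rL)$ points violate (R2). Thus (R2) fails for this $t$ on at most $|U|/L$ points.

There are at most $m(m+1)/2+m\le L/2$ conditions in all.
\end{proof}

The next lemma is where the antichains are used. It says that a column takes a large share of a box, unless the depth drops at some finer scale.

\begin{lemma}\label{lem:column}
Let $p$ be regular and let $0\le i\le k$. Then the box of scale $i$ that contains $p$ has at least $\min_{i\le t\le k}d_t(p)/(rL)$ points of $U$ in the column of $p$.
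\end{lemma}
\begin{proof}
This is clear for $i=k$, so let $i<k$. For $i\le t\le k$, let $N_t$ be the set of points $q\preceq p$ of $U$ in the $(t,j(t))$-box of $p$. Let $S_t$ be the set of points $q\preceq p$ of $U$ in the $(t,j(i))$-box of $p$. For $t<k$, let $N'_t$ be the part of $N_t$ in the $(t+1)$-strip of $p$.

Since $j(t)\le j(i)$, the set $S_t$ is the part of $N_t$ in the $j(i)$-band of $p$. By Lemma~\ref{lem:boxes}(a), $N_t$ is an antichain. So both coordinates are monotone along $N_t$, and its last point is $p$. Therefore $S_t$ and $N'_t$ are both final segments of $N_t$. Their intersection is $S_{t+1}$, and hence
\[|S_{t+1}|=\min\{|S_t|,|N'_t|\}.\]
Since $S_i=N_i\supseteq N'_i$, we get $|S_k|=\min_{i\le t<k}|N'_t|$. By (R2) we have $|N'_t|\ge d_t(p)/(rL)$. Finally, $S_k$ lies both in the column of $p$ and in its box of scale $i$.
\end{proof}

\subsection{Shallow Points and Deep Points}

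\begin{proof}[Proof of Lemma~\ref{lem:recursion}]
Set $\Delta:=r^2L\tau$. For $s<t$, call a regular point $p$ \emph{$(s,t)$-deep} if $d_s(p)>\Delta\, d_t(p)$. Call a regular point \emph{shallow} if it is not $(s,t)$-deep for any $s<t$. There are at most $m^2$ pairs $s<t$. So, by Lemma~\ref{lem:regular}, one of the following two cases occurs.

\medskip\noindent\emph{Case 1: The set $W$ of shallow points has size at least $|U|/4$.}
Consider a box of scale $i$ with $d$ points of $U$. By Lemma~\ref{lem:column}, a column that meets $W$ in this box has at least $d/(\Delta rL)$ points of $U$ in the box. Thus the points of $W$ in the box lie in at most $\Delta rL$ columns.

Let $p<q$ be a cover pair of $V$ with $p,q\in W$. For some $1\le i\le k$, the two points are in the same $(i-1)$-strip but in different $i$-strips. By Lemma~\ref{lem:boxes}(b), $q$ is in the $(i-1,j^-(i))$-box of $p$. This box is a union of at most $r^2$ boxes of scale $i$. Hence, for fixed $p$, all such points $q$ lie in at most
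\[E:=mr^2\cdot\Delta rL=2^{O(m)}\tau\]
columns. The column of $p$ is not one of them.

Select each column independently with probability $1/(2E)$. Keep a point $p\in W$ if its column is selected and none of those other columns is selected. The kept points are independent in $V$, and each point of $W$ is kept with probability at least $1/(4E)$. Together with \eqref{eq:U} this gives $|V|/\alpha(V)\le16\cdot4^mE=2^{O(m)}\tau$.

\medskip\noindent\emph{Case 2: For some $s<t$, the set $W$ of $(s,t)$-deep points has size at least $|U|/(4m^2)$.}
We get rid of the cover pairs of $V$ inside $W$ in three steps. Each step uses Lemma~\ref{lem:coarse}.

First, replace the $x$-coordinate of each point of $W$ by its $s$-strip. This leaves at most $a_1:=r^s$ distinct $x$-coordinates. So there is a set $W_1\subseteq W$ of size at least $|W|/R(a_1)$ that contains no cover pair of $V$ between different $s$-strips.

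Second, treat the points of $W_1$ in each $t$-strip as a separate configuration. Each of these has at most $a_2:=r^{k-t}$ distinct $x$-coordinates. So there is a set $W_2\subseteq W_1$ of size at least $|W_1|/R(a_2)$ that contains no cover pair of $V$ inside a $t$-strip.

Third, consider a cover pair of $V$ that remains in $W_2$. Its points are in the same $s$-strip and in different $t$-strips. By Lemma~\ref{lem:boxes}(b) they are in the same $(s,j^-(t))$-box, and by Lemma~\ref{lem:boxes}(a) they are in different $j(s)$-bands. Let $Z$ be an $(s,j^-(t))$-box with $z$ points of $U$. As $j(s)\ge j^-(t)$, the $j(s)$-bands divide $Z$ into boxes of scale $s$. By (R1), every $p\in W\cap Z$ satisfies
\[d_s(p)>\Delta\, d_t(p)\ge\frac{z}{a_3},\qquad\text{where } a_3:=\frac{Lr^{t-s+1}}{\Delta}.\]
Hence $W\cap Z$ meets at most $a_3$ of the $j(s)$-bands. In particular $a_3\ge1$, since $W$ is nonempty. Treat each set $W_2\cap Z$ as a separate configuration, with each $y$-coordinate replaced by its $j(s)$-band. It has at most $a_3$ distinct $y$-coordinates. We obtain a set $W_3\subseteq W_2$ of size at least $|W_2|/R(a_3)$ that is independent in $V$.

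Altogether $|V|/\alpha(V)\le4m^2\,4^m R(a_1)R(a_2)R(a_3)$, and
\[a_1a_2a_3=\frac{Lr^{k+1}}{\Delta}\le\frac{Lr^2a}{\Delta}=\frac a\tau.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $b_1:=0$ and $b_{t+1}:=3b_t+1$, so that $b_t\le3^t$. We claim that
\[R(a)\le a^{1/t}\Lambda^{b_t}\qquad\text{for all integers } t\ge1\text{ and all } 1\le a\le n.\]
For $t=1$ this is the bound $R(a)\le a$. Assume the claim for $t$, and apply Lemma~\ref{lem:recursion} with $\tau:=a^{1/(t+1)}$. Every product in the supremum is at most $(a/\tau)^{1/t}\Lambda^{3b_t}=\tau\Lambda^{3b_t}$. Thus $R(a)\le\tau\Lambda^{3b_t+1}$, which is the claim for $t+1$.

Take $a=n$ and $t=\lceil\frac18\log\log n\rceil$. Then $3^t=O((\log n)^{1/4})$, and therefore
\[\log R(n)\le\frac{8\log n}{\log\log n}+O\big((\log n)^{3/4}\big)=O\left(\frac{\log n}{\log\log n}\right).\qedhere\]
\end{proof}

\section{Point Sets with Small Independence Number}
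In this section we prove Theorem~\ref{thm:lower}. A bound on $\alpha(P)/|P|$ for a single set $P$ is too weak to carry through a product. We instead work with many point sets at once, and we bound an operator norm. Below, $\|\cdot\|$ is the Euclidean norm of a vector or the corresponding operator norm of a matrix.

\begin{definition}[Array]
An $(N,D)$-array is a family $(P_{ij})_{i,j\in[D]}$ of subsets of $[N]^2$, each in general position. Its density is $\sum_{i,j}|P_{ij}|/(D^2N)$.
\end{definition}

Choose an independent set $I_{ij}$ in each $P_{ij}$. Let $M$ be the $0/1$ matrix, with rows and columns indexed by $[D]\times[N]$, that has a $1$ in row $(i,x)$ and column $(j,y)$ exactly when $(x,y)\in I_{ij}$. We call the array \emph{$\rho$-good} if $\|M\|\le\rho D$ for every such choice. Equivalently,
\begin{equation}\label{eq:good}
\sum_{i,j}\ \sum_{(x,y)\in I_{ij}}F(i,x)\,G(j,y)\le\rho D\,\|F\|\,\|G\|
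\end{equation}
for every choice of the sets $I_{ij}$ and all nonnegative functions $F,G$ on $[D]\times[N]$.

\begin{lemma}\label{lem:extract}
A $\rho$-good array of density $\delta>0$ has a nonempty member $P$ with $\alpha(P)\le(\rho/\delta)|P|$.
\end{lemma}
\begin{proof}
With $F=G=1$, inequality \eqref{eq:good} gives $\sum\alpha(P_{ij})\le\rho D^2N=(\rho/\delta)\sum|P_{ij}|$.
\end{proof}

\subsection{The Initial Array}

\begin{lemma}\label{lem:base}
There is a $\frac1{40}$-good array of density $1$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:cpst} with $4\gamma=40^{-4}$. Realize the resulting order as a set $P\subseteq[N]^2$ of $N$ points in general position. Let $D$ be large. For $i,j\in[D]$, choose $\theta_{ij}\in[N]$ uniformly and independently, and set
\[P_{ij}:=\{((x+\theta_{ij})\bmod N,\ y)\colon(x,y)\in P\}.\]
The shift cuts $P$ by a vertical line and exchanges the two parts. A cover pair of $P$ inside one part remains a cover pair. Hence $\alpha(P_{ij})\le2\gamma N$.

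Consider the bipartite graph that joins $(i,x)$ to $(j,y)$ when $(x,y)\in P_{ij}$. Fix $i,j,x$, and let $(j,y)$ be the neighbor of $(i,x)$ with first entry $j$. For each pair $(i',j')$ there is at most one closed walk of the form $(i,x),(j,y),(i',x'),(j',y')$. Fewer than $2D$ pairs have $i'=i$ or $j'=j$.

For the other pairs, condition on all shifts with first index $i$ or second index $j$. These determine $x'$ and $y'$. The walk then closes exactly when $(x',y')\in P_{i'j'}$. This event has probability $1/N$, independently for different pairs $(i',j')$. Apply the Chernoff bound and a union bound over the $D^2N$ triples $(i,j,x)$. For large $D$ we can thus fix the shifts so that each edge is the first edge of at most $2D^2/N$ such closed walks.

A matrix $M$ as above selects at most $2\gamma ND^2$ edges. The trace of $(MM^{T})^2$ counts the closed walks along selected edges. Therefore
\[\|M\|^4\le\operatorname{tr}\big((MM^{T})^2\big)\le2\gamma ND^2\cdot\frac{2D^2}{N}=\left(\frac D{40}\right)^4.\qedhere\]
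\end{proof}

\subsection{Squaring an Array}

\begin{lemma}\label{lem:square}
Suppose that there is a $\rho$-good $(N,D)$-array of density $\delta$, where $\rho\le1$. Let $K$ be a positive integer, and set $N':=4(NKD)^2$ and $D':=DK^3$. If
\begin{equation}\label{eq:K}
3\ln(4D'N')\le\rho^2K^{1/4},
\end{equation}
then there is a $5\rho^2$-good $(N',D')$-array of density $\delta^2/4$.
\end{lemma}

Each new point set is a grid in which every column and every row carries an old point set, with the old points blown up into antichains. The antichains are moved by random offsets, so that the weights $F$ and $G$ cannot exploit their inner structure.

\paragraph{The construction.}
Let $(P_{ij})$ be the given array. For $i\in[D']$ write $\bar\imath:=i\bmod D$, and define $\bar\jmath$ in the same way. The grid has \emph{columns} $a=(u,\kappa,c)$ and \emph{rows} $b=(v,\lambda,d)$, both ranging over $[N]\times[K]\times[D]$. We identify $[N']$ with
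\[\big([N]\times[K]\times[D]\big)\times[N]\times[2K]\times[2D]\]
in lexicographic order. A \emph{slot} is a set of $2D$ elements of $[N']$ that differ only in the last entry. A \emph{window} is a union of $2K$ slots whose elements differ only in the last two entries.

For all $i,j\in[D']$ and all values of the other arguments, we will choose \emph{offsets}
\[\theta(i,j,a,v),\ \theta'(i,j,b,u)\in[K]\qquad\text{and}\qquad\phi(i,j,a,v,\lambda),\ \phi'(i,j,b,u,\kappa)\in[D].\]
A \emph{cell} is a tuple $e=(i,j,a,b)$ for which there exist $w$ and $z$ with
\[(w,v)\in P_{c\bar\jmath}\qquad\text{and}\qquad(u,z)\in P_{\bar\imath d}.\]
These $w$ and $z$ are unique. The cell contributes to the new set $Q_{ij}$ the point $(x_e,y_e)$, where
\begin{align*}
x_e&:=\big(a,\ w,\ \theta(i,j,a,v)+K-1-\lambda,\ \phi(i,j,a,v,\lambda)+D-1-d\big),\\
y_e&:=\big(b,\ z,\ \theta'(i,j,b,u)+K-1-\kappa,\ \phi'(i,j,b,u,\kappa)+D-1-c\big).
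\end{align*}
For fixed $i,j,a,v$, the coordinate $x_e$ strictly decreases as $(\lambda,d)$ increases. So these points form an antichain, and the same holds for fixed $i,j,b,u$. Within a column, different values of $v$ give different values of $w$, and similarly within a row. It follows that $Q_{ij}$ is in general position.

Next we count the cells. The first condition on a cell involves only $(j,c,v)$. Together with the free entry $\kappa$, it has $K(D'/D)\delta D^2N$ solutions $(j,\kappa,c,v)$. The second condition has equally many solutions $(i,\lambda,d,u)$. So there are $(\delta D'KDN)^2=\delta^2D'^2N'/4$ cells, and $(Q_{ij})$ has density $\delta^2/4$.

It remains to choose the offsets so that the new array is $5\rho^2$-good. For a function $F$ on $[D']\times[N']$, let $\bar F(i,x)$ be the average of $F(i,\cdot)$ over the slot of $x$. For $0/1$-valued functions $J(i,j,a,v)$ and $T(i,j,b,u)$, let $J_e$ and $T_e$ be their values at the arguments given by the cell $e$.

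\begin{lemma}\label{lem:mainterm}
Fix any offsets, and let $I_{ij}$ be independent in $Q_{ij}$ for all $i,j$. Let $J(i,j,a,v)$ indicate that $I_{ij}$ has a point in column $a$ and in a row with first entry $v$. Let $T(i,j,b,u)$ indicate that $I_{ij}$ has a point in row $b$ and in a column with first entry $u$. Then, for all $F,G\ge0$,
\[\sum_eJ_eT_e\,\bar F(i,x_e)\,\bar G(j,y_e)\le\tfrac12\rho^2D'\,\|F\|\,\|G\|.\]
\end{lemma}
\begin{proof}
Fix $i,j$ and $a=(u,\kappa,c)$. We claim that the points $(w,v)\in P_{c\bar\jmath}$ with $J(i,j,a,v)=1$ are independent in $P_{c\bar\jmath}$. Suppose that two of them form a cover pair $(w,v)<(w',v')$. Let $p$ and $q$ be corresponding points of $I_{ij}$ in column $a$; then $p<q$. As $I_{ij}$ is independent, some $o\in Q_{ij}$ satisfies $p<o<q$. This point is also in column $a$, so it corresponds to some $(w'',v'')\in P_{c\bar\jmath}$ with $w\le w''\le w'$ and $v\le v''\le v'$. Points of the column with the same $v$ form an antichain, so $v''\notin\{v,v'\}$. By general position, $(w,v)<(w'',v'')<(w',v')$, a contradiction. The symmetric claim holds for $T$ and $P_{\bar\imath d}$.

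The slot of $x_e$ and the value $J_e$ do not depend on $d$. The slot of $y_e$ and the value $T_e$ do not depend on $c$. Hence the sum in the lemma is the inner product of two vectors $\mathbf A$ and $\mathbf B$, indexed by $(i,j,u,\kappa,v,\lambda)$, where
\[\mathbf A:=\sum_cJ(i,j,a,v)\,\bar F\big(i,(a,w,\theta(i,j,a,v)+K-1-\lambda)\big).\]
Here $a=(u,\kappa,c)$, the value $w$ is given by $(w,v)\in P_{c\bar\jmath}$, the last argument names a slot, and terms with $J=0$ are omitted. The vector $\mathbf B$ is the symmetric sum over $d$.

Let $f(i,a,w)$ be the Euclidean norm of the vector of the $2K$ slot averages of $F(i,\cdot)$ in the window $(a,w)$. By convexity, $\|f\|^2\le\|F\|^2/(2D)$. By the triangle inequality,
\begin{equation}\label{eq:triangle}
\Big(\sum_\lambda\mathbf A^2\Big)^{1/2}\le\sum_cJ(i,j,a,v)\,f(i,a,w).
\end{equation}
Fix $i,u,\kappa$, and let $j$ range over one of the $D'/D$ sets on which $\lfloor j/D\rfloor$ is constant. The claim gives an independent set in each $P_{c\bar\jmath}$. Let $M$ be the matrix of these sets, so that $\|M\|\le\rho D$. As a function of $(\bar\jmath,v)$, the right side of \eqref{eq:triangle} is $M^{T}$ applied to the vector $(c,w)\mapsto f(i,(u,\kappa,c),w)$. Summing the squares over all choices, we obtain
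\[\|\mathbf A\|^2\le\frac{D'}{D}\,(\rho D)^2\,\|f\|^2\le\tfrac12\rho^2D'\|F\|^2.\]
In the same way $\|\mathbf B\|^2\le\frac12\rho^2D'\|G\|^2$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

The next lemma lets us replace $F$ and $G$ by their slot averages. Define
\[\Xi(F,G):=\max_{J,T}\ \sum_eJ_eT_e\Big(F(i,x_e)\,G(j,y_e)-8\,\bar F(i,x_e)\,\bar G(j,y_e)\Big),\]
where the maximum is over all $0/1$-valued functions $J$ and $T$.

\begin{lemma}\label{lem:error}
The offsets can be chosen so that $\Xi(F,G)\le\rho^2D'\|F\|\,\|G\|$ for all $F,G\ge0$.
\end{lemma}
\begin{proof}
Choose all offsets uniformly and independently. We first fix two nonempty sets $A,B\subseteq[D']\times[N']$ and bound $\Xi(1_A,1_B)$.

A \emph{block} is a nonempty set of all cells with given $(i,j,u,v,c,d)$. It has $K^2$ cells, indexed by $(\kappa,\lambda)$, and they all have the same $w$ and $z$. For these cells write
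\[X_{\kappa\lambda}:=1_A(i,x_e),\quad Y_{\kappa\lambda}:=1_B(j,y_e),\quad f_{\kappa\lambda}:=\overline{1_A}(i,x_e),\quad g_{\kappa\lambda}:=\overline{1_B}(j,y_e).\]
To the block we assign the random variable
\[W:=\max_{J,T\in\{0,1\}^K}\ \sum_{\kappa,\lambda}J_\kappa T_\lambda\big(X_{\kappa\lambda}Y_{\kappa\lambda}-8f_{\kappa\lambda}g_{\kappa\lambda}\big).\]
Then $0\le W\le K^2$, and $\Xi(1_A,1_B)\le\sum W$, where the sum is over all blocks. We bound $\EXP(W)$ in two ways.

First, condition on all the offsets $\theta$ and $\theta'$. This fixes the numbers $f_{\kappa\lambda}$ and $g_{\kappa\lambda}$. The $2K^2$ variables $X_{\kappa\lambda},Y_{\kappa\lambda}$ now depend on distinct offsets, so they are independent. Each coordinate is uniform on half of its slot. Hence their means are at most $2f_{\kappa\lambda}$ and $2g_{\kappa\lambda}$, respectively. We use the inequality
\begin{equation}\label{eq:mgf}
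\EXP(\exp Z)\le\exp(2\,\EXP(Z))\qquad\text{for every random variable } Z \text{ with values in } [0,1].
\end{equation}
It shows that, for each of the $4^K$ choices of $J$ and $T$, the exponential of the sum has expectation at most $1$. Thus $\EXP(\exp W)\le4^K$, and Jensen's inequality gives $\EXP(W)\le2K$.

Second, let $2D\mu_\kappa$ be the number of elements $(i,x)\in A$ with $x$ in the window $((u,\kappa,c),w)$. Let $2D\nu_\lambda$ be the number of elements $(j,y)\in B$ with $y$ in the window $((v,\lambda,d),z)$. Set $\mu:=\sum_\kappa\mu_\kappa$ and $\nu:=\sum_\lambda\nu_\lambda$. The slot of each coordinate is uniform among $K$ slots of its window. So, without any conditioning, $\EXP(X_{\kappa\lambda})\le2\mu_\kappa/K$ and $\EXP(Y_{\kappa\lambda})\le2\nu_\lambda/K$, and these two variables are independent. As $W\le\sum X_{\kappa\lambda}Y_{\kappa\lambda}$, we get $\EXP(W)\le4\mu\nu/K^2$.

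The geometric mean of the two bounds gives
\[\EXP(W)\le\sqrt{8\mu\nu/K}\le2(\mu+\nu)/\sqrt K.\]
An element of $A$ is counted in at most $D'D$ blocks, because it determines $i,u,c,w$, and then $j$ determines $v$. Hence the numbers $\mu$ sum to at most $D'|A|/2$. Likewise the numbers $\nu$ sum to at most $D'|B|/2$. Therefore
\[\sum\EXP(W)\le\eta:=D'(|A|+|B|)/\sqrt K.\]

Divide the blocks into $D$ classes according to $(c-d)\bmod D$. Two blocks of the same class either differ in $(i,j,u,v)$, or differ in both $c$ and $d$. So the blocks of one class depend on pairwise disjoint sets of offsets. As in Janson~\cite{Janson}, apply H\"older's inequality across the classes. Then apply \eqref{eq:mgf} to each $W/K^2$. This gives
\[\EXP\left(\exp\frac{\sum W}{DK^2}\right)\le\exp\frac{2\eta}{DK^2}.\]
Set $H:=D'N'$. Since $D'=DK^3$, Markov's inequality and \eqref{eq:K} yield
\[\PR\Big(\sum W\ge3\eta\Big)\le\exp\big(-\sqrt K(|A|+|B|)\big)\le(4H)^{-|A|-|B|}.\]
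The sum of this bound over all nonempty $A$ and $B$ is $\big((1+\frac1{4H})^H-1\big)^2<1$. So we can fix the offsets such that $\Xi(1_A,1_B)\le3D'(|A|+|B|)/\sqrt K$ for all $A$ and $B$.

We also have $\Xi(1_A,1_B)\le D'\min\{|A|,|B|\}$, because each $Q_{ij}$ is in general position. The geometric mean of these two bounds gives
\[\Xi(1_A,1_B)\le3K^{-1/4}D'\sqrt{|A||B|}.\]

Finally, let $F,G\ge0$ be arbitrary. Write $F=\int_0^\infty1_{A_s}\,ds$, where $A_s:=\{F>s\}$, and decompose $G$ in the same way. If $F_1\ge\dots\ge F_H$ are the values of $F$, then
\[\int_0^\infty\sqrt{|A_s|}\,ds=\sum_{h=1}^HF_h\big(\sqrt h-\sqrt{h-1}\big)\le\sum_{h=1}^H\frac{F_h}{\sqrt h}\le\|F\|\sqrt{1+\ln H}.\]
Since $\Xi$ is a maximum of bilinear forms, it follows that
\[\Xi(F,G)\le3K^{-1/4}(1+\ln H)\,D'\|F\|\,\|G\|.\]
By \eqref{eq:K}, this is at most $\rho^2D'\|F\|\,\|G\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:square}]
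Use the offsets of Lemma~\ref{lem:error}. Given independent sets $I_{ij}\subseteq Q_{ij}$, define $J$ and $T$ as in Lemma~\ref{lem:mainterm}. Every cell whose point is in $I_{ij}$ has $J_eT_e=1$. Hence the left side of \eqref{eq:good} is at most
\[\sum_eJ_eT_e\,F(i,x_e)\,G(j,y_e)\le8\cdot\tfrac12\rho^2D'\|F\|\,\|G\|+\Xi(F,G)\le5\rho^2D'\|F\|\,\|G\|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Start with the $(N_0,D_0)$-array of Lemma~\ref{lem:base}. Let $K_0\ge\max\{N_0,D_0,4\}$ be a large integer constant. For $t\ge0$ set
\[K_t:=K_0^{2^t},\qquad\rho_t:=\tfrac15\,8^{-2^t},\qquad\delta_t:=4\cdot4^{-2^t},\]
and let $D_{t+1}:=D_tK_t^3$ and $N_{t+1}:=4(N_tK_tD_t)^2$. Then $\rho_0=\frac1{40}$, $\delta_0=1$, $\rho_{t+1}=5\rho_t^2$, and $\delta_{t+1}=\delta_t^2/4$. By induction,
\[D_t\le K_0^{3\cdot2^t}\qquad\text{and}\qquad N_t\le K_0^{(5t+1)2^t}.\]
Condition \eqref{eq:K} at step $t$ therefore follows from
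\[30(t+2)2^t\ln K_0\le\tfrac1{25}\big(K_0^{1/4}/64\big)^{2^t}.\]
For large $K_0$ this holds at $t=0$. It then holds for all $t$, because at each step the left side grows by a factor of at most $3$ and the right side by a factor of at least $3$.

By Lemma~\ref{lem:square}, for every $t$ there is a $\rho_t$-good $(N_t,D_t)$-array of density $\delta_t$. By Lemma~\ref{lem:extract}, it has a nonempty member $P_t$ with $|P_t|\le N_t$ and $\alpha(P_t)\le2^{-2^t}|P_t|$.

Given a large $n$, take the largest $t$ with $K_0^{(5t+1)2^t}\le\sqrt n$. Then $2^t=\Omega(\log n/\log\log n)$. Place $\lfloor n/|P_t|\rfloor$ copies of $P_t$, each one below and to the right of the previous one. Continue in the same direction with fewer than $\sqrt n$ single points, to reach $n$ points in total. The resulting set $P$ is in general position, and
\[\alpha(P)\le2^{-2^t}n+\sqrt n\le n^{1-c/\log\log n}\]
for some constant $c>0$.
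\end{proof}

\section{From Independent Sets to Colorings}
We now deduce Theorem~\ref{thm:main}. The passage from independent sets to conflict-free colorings is the standard one from~\cite{ELRS,HS}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a point set in general position, the Delaunay graph is the union of two Hasse diagrams: that of the set itself and that of its reflection in a vertical line. Also, every conflict-free coloring is a proper coloring of the Delaunay graph. Hence the set of Theorem~\ref{thm:lower} gives all the lower bounds on numbers of colors and both upper bounds on independence numbers.

For the other direction, let $P$ be a set of $n$ points. A small perturbation puts $P$ in general position, and every subset that was cut out by a rectangle is still cut out by one. Set $R:=n^{C/\log\log n}$, with $C$ as in Theorem~\ref{thm:upper}.

Let $P'\subseteq P$. Apply Theorem~\ref{thm:upper} to $P'$, and then apply it to the reflection of the independent set that it gives. By Lemma~\ref{lem:coarse}, the result is independent in the Delaunay graph of $P'$. It has at least $|P'|/R^2$ points.

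Color $P$ in rounds. In round $i$, give color $i$ to such an independent set in the Delaunay graph of the points that are still uncolored. After $O(R^2\log n)=n^{O(1/\log\log n)}$ rounds all points are colored.

Consider a rectangle that meets $P$, and let $i$ be the largest color in it. Suppose that this color appears there more than once. Among the pairs of color $i$ in the rectangle, take one whose bounding rectangle is minimal under inclusion. That bounding rectangle contains no other point of color $i$ or larger. So the pair was a Delaunay edge in round $i$, a contradiction. Thus the coloring is conflict-free. In particular it is a proper coloring of the Delaunay graph and of the Hasse diagram.
\end{proof}

\vspace{10pt}\noindent{\bf Remark.}
Theorem~\ref{thm:main} also gives a bound for axis-parallel boxes in $\Re^d$, where $d\ge3$. Apply the Erd\H{o}s--Szekeres theorem $d-2$ times to $n$ points in general position. This gives $n^{2^{2-d}}$ points on which the last $d-1$ coordinates are monotone functions of each other. On these points, boxes behave like rectangles in the plane. Hence the Delaunay graph for boxes has an independent set of size $n^{2^{2-d}-o(1)}$, and the greedy procedure above uses $n^{1-2^{2-d}+o(1)}$ colors.

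\section{Conclusions}
We showed that $n^{\Theta(1/\log\log n)}$ colors are sufficient, and sometimes necessary, for a conflict-free coloring of $n$ points with respect to axis-parallel rectangles. The factor $\log\log n$ has the same origin in both bounds. It is the number of rounds of a recursion in which the logarithm of the problem size changes by a constant factor per round. We made no attempt to optimize the constants, and it would be interesting to know whether $(\log\CF(n))(\log\log n)/\log n$ has a limit.

The main question that remains is the case of boxes in $\Re^3$. Lemma~\ref{lem:column} relies on the fact that an antichain in the plane is monotone in both coordinates, and this has no analogue in higher dimensions. We do not know whether $n^{o(1)}$ colors suffice there.

\begin{thebibliography}{99}
\bibitem{AEGR} D.~Ajwani, K.~Elbassioni, S.~Govindarajan, and S.~Ray. Conflict-free coloring for rectangle ranges using $O(n^{.382})$ colors. \emph{Discrete \& Computational Geometry}, 48, 2012.

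\bibitem{BDMSSS} A.~Biniaz, J.-L.~De Carufel, A.~Maheshwari, M.~Smid, S.~Smorodinsky, and M.~Stojakovi\'{c}. Polychromatic coloring of tuples in hypergraphs. In \emph{Symposium on Computational Geometry}, 2025. arXiv:2503.22449.

\bibitem{Chan} T.~M.~Chan. Conflict-free coloring of points with respect to rectangles and approximation algorithms for discrete independent set. In \emph{Symposium on Computational Geometry}, 2012.

\bibitem{CPST} X.~Chen, J.~Pach, M.~Szegedy, and G.~Tardos. Delaunay graphs of point sets in the plane with respect to axis-parallel rectangles. \emph{Random Structures \& Algorithms}, 34(1):11--23, 2009.

\bibitem{CS} K.~L.~Clarkson and P.~W.~Shor. Applications of random sampling in computational geometry, II. \emph{Discrete \& Computational Geometry}, 4, 1989.

\bibitem{ELRS} G.~Even, Z.~Lotker, D.~Ron, and S.~Smorodinsky. Conflict-free colorings of simple geometric regions with applications to frequency assignment in cellular networks. \emph{SIAM Journal on Computing}, 33, 2003. Preliminary version in FOCS 2002.

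\bibitem{HS} S.~Har-Peled and S.~Smorodinsky. Conflict-free coloring of points and simple regions in the plane. \emph{Discrete \& Computational Geometry}, 34, 2005.

\bibitem{Janson} S.~Janson. Large deviations for sums of partly dependent random variables. \emph{Random Structures \& Algorithms}, 24, 2004.

\bibitem{JKSY} B.~Jartoux, C.~Keller, S.~Smorodinsky, and Y.~Yuditsky. Conflict-free colouring of subsets. arXiv:2207.01041, 2022.

\bibitem{JKL} Z.~Jin, M.~Kwan, and L.~Lichev. Colouring random Hasse diagrams and box-Delaunay graphs. Preprint, 2025.

\bibitem{KN} I.~K\v{r}\'{\i}\v{z} and J.~Ne\v{s}et\v{r}il. Chromatic number of Hasse diagrams, eyebrows and dimension. \emph{Order}, 8, 1991.

\bibitem{MP} J.~Matou\v{s}ek and A.~P\v{r}\'{\i}v\v{e}tiv\'{y}. The minimum independence number of a Hasse diagram. \emph{Combinatorics, Probability and Computing}, 15, 2006.

\bibitem{Survey} S.~Smorodinsky. Conflict-free coloring and its applications. arXiv:1005.3616, 2010.

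\bibitem{ST} A.~Suk and I.~Tomon. Hasse diagrams with large chromatic number. \emph{Bulletin of the London Mathematical Society}, 53, 2021.
\end{thebibliography}

\end{document}
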